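\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Rational homology balls with many 3-handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Some three-manifolds bound rational homology balls, but none that can be built without a 3-handle. We show that the number of 3-handles required can be arbitrarily large, even when the boundary is a hyperbolic integral homology sphere. We also give examples that bound $\Z_2$-homology balls. The balls are obtained by folding along symmetries of order two and three. The lower bounds come from signatures of finite covers and, for integral homology spheres, from instantons.
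\end{abstract}
\maketitle

\section{Introduction}

For a closed three-manifold $Y$ that bounds a smooth rational homology ball, let $h_3(Y)$ denote the least number of 3-handles in a handle decomposition of any such ball. If $K\subset S^3$ is smoothly slice and $q$ is a power of a prime $p$, then the cyclic branched cover $\Sigma_q(K)$ bounds a $\Z_p$-homology ball. If $K$ is ribbon, this ball can be built without 3-handles. The slice-ribbon problem thus has a counterpart for three-manifolds over each coefficient ring $R$. Does an $R$-homology sphere that bounds an $R$-homology ball always bound one without 3-handles? If not, does some fixed number of 3-handles always suffice?

For $R=\Z$ the first question is recorded as open in~\cite{ADHLP}; see also~\cite{DLVW}. For $R=\Q$ its answer is negative. Fintushel and Stern~\cite{FS} found a rational homology ball bounded by $\Sigma(2,3,7)$, and every such ball has a 3-handle, since otherwise it would be an integral homology ball and the Rokhlin invariant would vanish. Akbulut and Larson~\cite{AL} found infinitely many examples of this kind, and Simone~\cite{Sim} proved a similar statement for torus bundles bounding rational homology circles. These arguments detect a single 3-handle.

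Large lower bounds are known for the other handles. Aceto, Golla and Lecuona~\cite{AGL} used Casson--Gordon signatures to bound the total number of handles of odd index. Aceto, Daemi, Hom, Lidman and Park~\cite{ADHLP} found integral homology spheres for which every rational homology ball has many 1-handles and 2-handles, and they point out that their method does not constrain the 3-handles. To our knowledge, no rational homology sphere with $h_3(Y)\geq2$ has appeared in the literature. We show that $h_3$ is unbounded.

\begin{thm}\label{thm:main1}
For every $h\geq0$ there is a hyperbolic integral homology sphere $Y$ that bounds a smooth $\Z[\frac12]$-homology ball and has $h_3(Y)>h$.
\end{thm}

The ring relevant to double branched covers is $\Z_2$. Here the Rokhlin invariant argument is unavailable, and we know of no earlier example that requires even one 3-handle.

\begin{thm}\label{thm:main2}
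For every $h\geq0$ there is a hyperbolic $\Z[\frac13]$-homology sphere $Y$ that bounds a smooth $\Z[\frac13]$-homology ball and has $h_3(Y)>h$.
\end{thm}

Together, these theorems answer both questions over every field.

\begin{cor}
For every field $\F$ and every $h\geq 0$, there is an $\F$-homology sphere that bounds a smooth $\F$-homology ball, but none with at most $h$ handles of index three.
\end{cor}

Our first construction draws on the work of Aceto, Meier, A.~N.~Miller, M.~Miller, Park and Stipsicz~\cite{AMMMPS} on the closures $K_n$ of the braids $(\sigma_1\sigma_2^{-1})^n$. Following Kawauchi~\cite{Kaw}, they obtain rational homology balls by folding the 0-surgery on $K_n$ along an orientation-reversing involution. They obstruct sliceness in the 3-fold cover, working modulo the period $n$ in cases where $t^2+t+1$ is irreducible, so that symmetry restricts the possible metabolizers. We use such a ball for the figure-eight knot $K_2$, and our mod $2$ analysis of the 3-fold cover of this knot resembles their argument. The manifolds of Theorem~\ref{thm:main1} come from inserting many copies of its exterior into $P\#-P$, where $P$ is the Poincar\'e sphere. For Theorem~\ref{thm:main2} we introduce a version of the folding construction in which the symmetry has order three.

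The two lower bounds have the same mechanism. In the ball that we construct, many commutators of boundary curves lie in the third lower central subgroup of the fundamental group of a finite cover. By tying knots of large signature into the boundary, we force this to happen in every ball with few 3-handles. Each independent relation of this kind requires a class in the second homology of the cover, and a ball with few 3-handles has too few such classes.

Several of the tools are borrowed. Comparing signatures of covers with numbers of handles goes back to Casson and Gordon~\cite{CG}. The use of inserted knots to overcome a Cheeger--Gromov bound is due to Cochran, Orr and Teichner~\cite{COT} and Cochran and Teichner~\cite{CT}, and knots are inserted in mirror pairs in, for example,~\cite{Mil}. The finite cover in the proof of Theorem~\ref{thm:main1} is supplied by a theorem of~\cite{ADHLP}, which builds on work of Taubes~\cite{Tau} and Daemi~\cite{Dae}.

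\begin{rem}
Every integral homology sphere bounds a contractible topological four-manifold~\cite{Fre}. Hence no restriction on the homotopy type of topological fillings could prove Theorem~\ref{thm:main1}. The proof of Theorem~\ref{thm:main2} uses no gauge theory.
\end{rem}

We do not settle the case $R=\Z$, since the balls we construct have torsion in their homology.

\begin{quest}
Is there an integral homology sphere $Y$ with $h_3(Y)>0$ that bounds a smooth integral homology ball? Is there one that bounds a smooth $\Z_2$-homology ball?
\end{quest}

Section~\ref{sec:balls} constructs the examples and the balls they bound, and Section~\ref{sec:obstruct} proves the lower bounds. Two elementary computations are deferred to Appendix~\ref{app}. All manifolds are smooth, compact and oriented unless stated otherwise, and homology has integer coefficients by default.

\section{Three-manifolds bounding rational homology balls}\label{sec:balls}

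Let $\gamma$ be a framed knot in a three-manifold $M$, and let $A\subset S^3$ be a knot with exterior $E(A)$. The \emph{infection} $M(\gamma;A)$ is obtained by replacing a tubular neighborhood $\nu(\gamma)$ with $E(A)$. The meridian of $A$ is glued to the framing curve of $\gamma$, and the longitude of $A$ to the meridian of $\gamma$. We use the same notation for infection along the components of a link.

The standard degree one map $E(A)\to\nu(\gamma)$ gives a \emph{collapse} $M(\gamma;A)\to M$, which is an isomorphism on homology. If a homomorphism defined on $\pi_1(M(\gamma;A))$ has cyclic image on $\pi_1(E(A))$, then it kills the longitude of $A$ and factors through the collapse. It is enough for this image to be nilpotent, because a nilpotent group with cyclic abelianization is cyclic.

We begin with the examples for Theorem~\ref{thm:main1}. From now on, $J=K_2$ is the figure-eight knot. Choose a framed link $\eta=\eta_1\cup\dots\cup\eta_n$ in $P=\Sigma(2,3,5)$ whose components represent elements of order three in the binary icosahedral group $\pi_1(P)$. Let $\delta_i$ be a small 0-framed meridian of $\eta_i$. Infect $P$ by $J$ along every $\eta_i$ and by a knot $A_i$ along $\delta_i$, and call the resulting integral homology sphere $P'$. In $P'$, the meridian of $A_i$ is isotopic to the longitude of the $i$th copy of $J$.

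\begin{prop}\label{prop:ball2}
For any knots $A_1,\dots,A_n$, the manifold $P'\#-P$ bounds a $\Z[\frac12]$-homology ball.
\end{prop}

This follows from the strong negative amphichirality of $J$, through the next lemma.

\begin{lem}[{\cite{Kaw}; \cite[Proposition 2.2 and Lemma 2.3]{AMMMPS}}]\label{lem:kaw}
The knot $J$ bounds a smooth disk in a $\Z[\frac12]$-homology ball with boundary $S^3$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:ball2}]
Deleting a small ball centered on the disk of Lemma~\ref{lem:kaw} gives a concordance from $J$ to the unknot in a $\Z[\frac12]$-homology $S^3\times I$. Its exterior is a $\Z[\frac12]$-homology cobordism from $E(J)$ to a solid torus, with side boundary $T^2\times I$. This product matches meridians, and it matches longitudes because they are the slopes that vanish in rational homology. Gluing the exterior to $(M\smallsetminus\nu(\gamma))\times I$ shows that $M(\gamma;J)$ is $\Z[\frac12]$-homology cobordant to $M$, for any closed $M$ and any $\gamma$.

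Now perform the infections along the $\delta_i$ first. These curves form a 0-framed unlink, so the result is again $P$, and $\eta$ becomes some other framed link $\eta'$. Thus $P'=P(\eta';J)$ is $\Z[\frac12]$-homology cobordant to $P$. Removing a neighborhood of an arc that joins the two ends of the cobordism gives the required ball.
\end{proof}

We turn to the examples for Theorem~\ref{thm:main2}. Start with the torus $\mathbb{R}^2/\Z^2$ and the translation $\tau(x,y)=(x+\frac13,y)$. Take the equivariant connected sum with three tori at the orbit of $(\frac16,\frac12)$. This gives a surface $\Sigma$ of genus four on which $\tau$ acts freely, with quotient of genus two. The group $H_1(\Sigma)$ has a symplectic basis
\[
a_0,b_0,\quad a_1,b_1,\quad a_2,b_2,\quad u,v,
\]
where the pairs $a_i,b_i$ come from the three handles, $u$ is the class of the circle $\{y=0\}$, and $v$ is the class of the circle $\beta=\{x=0\}$. The map $\tau$ fixes $u$ and $v$ and raises subscripts by one modulo three.

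The circles $\beta$ and $\tau^{-1}\beta$ cobound an annulus with one handle, which we take to be the handle with subscript zero. So, with suitable base paths and loops $\alpha,\alpha'$ representing $a_0,b_0$, we have
\begin{equation}\label{eq:pair}
\beta=[\alpha,\alpha']^{\pm1}\cdot\tau^{-1}\beta\quad\text{in }\pi_1(\Sigma).
\end{equation}

The four classes
\begin{equation}\label{eq:lag}
c_1=2a_0+2a_1-a_2,\quad c_2=2b_0-b_1+2b_2,\quad c_3=u+a_0-a_2,\quad c_4=v-b_0+b_1
\end{equation}
have pairwise intersection number zero. They span a direct summand $L\leq H_1(\Sigma)$, since the quotient is free on $a_0,a_1,b_0,b_2$. The mapping class group acts transitively on Lagrangian summands, so we may fix a handlebody $H$ with $\partial H=\Sigma$ and $\ker(H_1(\Sigma)\to H_1(H))=L$.

For a three-manifold $N$ with $\partial N=\Sigma$, define the twisted double
\[
Y(N)=N\cup_\tau-N
\]
by identifying a point $x$ in the boundary of the first copy with $\tau(x)$ in the boundary of the second.

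\begin{prop}\label{prop:ball3}
If $N$ is obtained from $H$ by infections, then $H_1(Y(N))\cong(\Z_3)^4$ and $Y(N)$ bounds a $\Z[\frac13]$-homology ball.
\end{prop}

\begin{proof}
We have $H_1(Y(N))=H_1(\Sigma)/(L+\tau^{-1}L)$, which is computed in Lemma~\ref{lem:homology}.

Let $D=(\Sigma\times D^2)/\Z_3$, where the generator acts by $\tau$ on $\Sigma$ and by a rotation of order three on $D^2$. This is a disk bundle over $\Sigma/\tau$, and its boundary fibers over the circle with fiber $\Sigma$. Form
\[
X(N)=D\cup(N\times I)
\]
by gluing $\partial N\times I$ to a neighborhood of one fiber. The rest of $\partial D$ is a product $\Sigma\times I$. For the appropriate direction of rotation, we therefore have $\partial X(N)=Y(N)$.

The map $H_2(\Sigma)\to H_2(\Sigma/\tau)$ has degree three, and $H_2(N)=0$. There is a basis $a,b,z,w$ of $H_1(\Sigma/\tau)$ in which the covering map sends $a_i,b_i,u,v$ to $a,b,3z,w$. It sends $c_1,c_2,c_3,c_4$ to $3a,3b,3z,w$. Hence $H_1(\Sigma)\to H_1(N)\oplus H_1(D)$ is injective with cokernel $(\Z_3)^3$. By the Mayer--Vietoris sequence, the non-zero reduced homology groups of $X(N)$ are $H_1\cong(\Z_3)^3$ and $H_2\cong\Z_3$.
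\end{proof}

If $\tau$ had order two, then $X(N)$ would be a twisted interval bundle over the quotient of $Y(N)$ by a free orientation-reversing involution. This is the folding construction behind Lemma~\ref{lem:kaw}.

\section{Handle obstructions from signatures of finite covers}\label{sec:obstruct}

In this section we prove Theorems~\ref{thm:main1} and~\ref{thm:main2}. We first record what a bound on the number of 3-handles says about homology.

\begin{lem}\label{lem:count}
Let $X$ be a rational homology ball with at most $h$ handles of index three. Let $\wt X$ be a connected $k$-fold cover, $\F$ a field, and $p$ a prime.
\begin{enumerate}[(a)]
\item The group $\pi_1(X)$ is generated by the image of $\pi_1(\partial X)$ and $h$ further elements.
\item The cokernel of $H_1(\partial\wt X;\F)\to H_1(\wt X;\F)$ has dimension at most $hk$.
\item $b_2(\wt X;\F)\leq k-1+b_1(\wt X;\F)+hk$.
\item $\dim\big(H_2(\wt X)\otimes\Z_p\big)\leq k-1+b_1(\wt X;\Q)+hk$.
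\end{enumerate}
\end{lem}

\begin{proof}
We may cancel any 4-handles. Turned upside down, the decomposition builds $X$ from $\partial X\times I$ with no 0-handles and at most $h$ handles of index one. This gives (a) and (b). Part (c) follows from $\chi(\wt X)=k$ and $b_3(\wt X;\F)\leq hk$.

Let $m$ be the number of cyclic summands in the $p$-primary torsion of $H_2(\wt X)$. The universal coefficient theorem gives $b_3(\wt X;\Q)+m\leq b_3(\wt X;\Z_p)\leq hk$. So the dimension in (d) is
\[
b_2(\wt X;\Q)+m\leq b_2(\wt X;\Q)-b_3(\wt X;\Q)+hk=k-1+b_1(\wt X;\Q)+hk.\qedhere
\]
\end{proof}

For a group $G$, write $G_2=[G,G]$ and $G_3=[G,G_2]$. The next statement is the five-term exact sequence of $G\to G/G_2$, combined with the surjection $H_2(W)\to H_2(G)$ and tensored with $\Z_p$.

\begin{lem}[\cite{Sta}]\label{lem:stallings}
For a connected manifold $W$ with fundamental group $G$, there is an exact sequence
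\[
H_2(W)\otimes\Z_p\longrightarrow\Lambda^2H_1(W;\Z_p)\longrightarrow(G_2/G_3)\otimes\Z_p\longrightarrow0,
\]
in which the second map sends $x\wedge y$ to the commutator of loops representing $x$ and $y$.\qed
\end{lem}

\subsection{Relations forced by infection}

Let $M$ be a closed three-manifold and $\phi\colon\pi_1(M)\to\Gamma$ a homomorphism to a finite group. We use three standard properties of the signature defect $\rho(M,\phi)$.
\begin{enumerate}[($\rho$1)]
\item If $M=\partial W$ and $\phi$ extends over $W$, with associated $\Gamma$-cover $W_\Gamma$, then
\[
\rho(M,\phi)=\sigma(W_\Gamma)/|\Gamma|-\sigma(W).
\]
\item There is a constant $C_M$ with $|\rho(M,\phi)|\leq C_M$ for all $\Gamma$ and $\phi$ \cite{ChG,Cha}.
\item If $\phi(\gamma)$ has order $k$, and $\phi'$ is the composition of $\phi$ with the collapse, then
\[
\rho(M(\gamma;A),\phi')=\rho(M,\phi)+\frac1k\sum_{j=0}^{k-1}\sigma_A(e^{2\pi ij/k}),
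\]
where $\sigma_A$ is the Levine--Tristram signature.
\end{enumerate}
The last property is the usual infection formula; compare \cite[Sections 3 and 5]{COT}. We recall the reason for it. The 0-surgery on $A$ bounds a four-manifold $W_A$ of signature zero whose fundamental group is infinite cyclic and generated by the meridian. The $k$-fold cyclic cover of $W_A$ has signature $\sum_j\sigma_A(e^{2\pi ij/k})$. Identify the surgery solid torus in $\partial W_A$ with $\nu(\gamma)\times\{1\}\subset M\times I$. In the $\Gamma$-cover of the resulting cobordism, $|\Gamma|/k$ copies of the $k$-fold cover of $W_A$ are attached to a product. They are attached along solid tori that inject in their first homology, so the signatures add.

Consider a framed link in $M$ whose components are listed in pairs $(\gamma_1^+,\gamma_1^-),\dots,(\gamma_r^+,\gamma_r^-)$. We allow $\gamma_j^-$ to be empty, in which case it stands for the identity of $\pi_1(M)$.

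\begin{prop}\label{prop:force}
Given such a link and $h\geq0$, there are positive torus knots $A_1,\dots,A_r$ with the following property. Let $Y$ be obtained from $M$ by infecting along each $\gamma_j^+$ by $A_j$ and along each $\gamma_j^-$ by the mirror image of $A_j$. Let $X$ be a rational homology ball with $\partial X=Y$ and at most $h$ handles of index three. Let $\phi$ be a homomorphism from $\pi_1(X)$ to a finite group that has cyclic image on each inserted knot exterior, and denote the induced homomorphism on $\pi_1(M)$ also by $\phi$.

If the orders of $\phi(\gamma_j^+)$ and $\phi(\gamma_j^-)$ differ for some $j$, then for the largest such $j$ both elements are non-trivial.
\end{prop}

\begin{proof}
Suppose that the fundamental group of the link exterior has $g$ generators. Put
\[
C=C_M+1+g+4r+2h,\qquad N_j=20^j\lceil C\rceil,\qquad A_j=T_{2,2N_j+1}.
\]
Torus knot groups have two generators, so $\pi_1(Y)$ is generated by $g+4r$ elements. By Lemma~\ref{lem:count}(a), $\pi_1(X)$ is generated by $g+4r+h$ elements. Let $\Gamma$ be the image of $\phi$. Then $b_1(X_\Gamma)\leq|\Gamma|(g+4r+h)$, so Lemma~\ref{lem:count}(c) and ($\rho$1) give $|\rho(Y,\phi)|\leq1+g+4r+2h$.

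Let $k_j^\pm$ be the order of $\phi(\gamma_j^\pm)$, and let $-s_j(k)$ be the average of $\sigma_{A_j}$ over the $k$th roots of unity. By ($\rho$2) and ($\rho$3),
\begin{equation}\label{eq:sum}
\Big|\sum_{j=1}^r\big(s_j(k_j^+)-s_j(k_j^-)\big)\Big|\leq C.
\end{equation}
By Lemma~\ref{lem:signature}, we have $s_j(1)=0$ and $N_j/5\leq s_j(k)\leq2N_j$ for $k\geq2$. Let $j$ be the largest index with $k_j^+\neq k_j^-$. If one of these two orders were $1$, then the left side of~\eqref{eq:sum} would be at least
\[
\frac{N_j}5-\sum_{i<j}2N_i>\Big(\frac15-\frac2{19}\Big)N_j>\frac{N_j}{20}\geq C,
\]
which is impossible.
\end{proof}

\subsection{A finite cover from gauge theory}

Proposition~\ref{prop:force} is useful only when $\pi_1(X)$ has finite quotients that are non-trivial on the boundary. For integral homology spheres we obtain them from the case $n=1$ of \cite[Theorem 2]{ADHLP}.

\begin{thm}[\cite{ADHLP}]\label{thm:gauge}
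If $W$ is a cobordism from $P$ to $P$ with definite intersection form, then some non-trivial representation $\pi_1(P)\to SU(2)$ extends over $\pi_1(W)$.\qed
\end{thm}

There is no hypothesis on $H_1(W)$ or on the sign of the form. The theorem applies to either end of $W$, since reversing the orientation exchanges the ends.

\begin{prop}\label{prop:cover}
Let $P'$ be as in Section~\ref{sec:balls}, with $A_1,\dots,A_n$ positive torus knots. For any rational homology ball $X$ bounded by $P'\#-P$, there is a surjection $\psi$ from $\pi_1(X)$ to a finite group such that each copy of $\pi_1(E(J))$ has image of order three and each $\pi_1(E(A_i))$ has trivial image.
\end{prop}

\begin{proof}
Each of $J,A_1,\dots,A_n$ can be unknotted by changing positive crossings to negative ones. Realize these changes by surgeries on crossing circles in the inserted knot exteriors, with framings all equal to $+1$ or all equal to $-1$. Each exterior becomes the exterior of the unknot, with the same meridian and longitude. Hence the trace $T$ of these surgeries is a cobordism from $P'$ to $P$. The crossing circles are null-homologous in their knot exteriors and have zero mutual linking numbers, so $T$ is definite.

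The part of $T$ lying over one knot exterior is built, upside down, by attaching 2-handles to a thickened solid torus. Its fundamental group is therefore cyclic. Moreover, the meridian of the $i$th copy of $J$ is freely homotopic in $T$ to $\eta_i\subset P$.

Attach a 3-handle to $X$ along the connected sum sphere, and then glue on $T$. The result is a definite cobordism from $P$ to $P$. By Theorem~\ref{thm:gauge}, it has an $SU(2)$ representation $\theta$ that is non-trivial on the outgoing end. Proper normal subgroups of $\pi_1(P)$ have order at most two, so each $\theta(\eta_i)$ has order three. Thus $\theta$ maps each copy of $\pi_1(E(J))$ onto a group of order three. In particular it kills the longitude of the $i$th copy of $J$, hence the meridian of $A_i$, and hence all of $\pi_1(E(A_i))$.

The group $\theta(\pi_1(X))$ is finitely generated and linear, so it is residually finite. We take a finite quotient of it in which the $n$ meridians of the copies of $J$ survive.
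\end{proof}

\subsection{Proofs of the main theorems}

We first dispose of hyperbolicity, using an argument from~\cite{ADHLP}.

\begin{lem}\label{lem:hyp}
If $Y$ bounds a rational homology ball, then it is integrally homology cobordant to a hyperbolic three-manifold $Y'$ with $h_3(Y')\geq h_3(Y)-1$.
\end{lem}

\begin{proof}
Attach a 1-handle to $Y\times I$. By \cite[Theorem 1.1]{Mye}, there is a hyperbolic knot in $Y\#(S^1\times S^2)$ homotopic to $S^1\times\{\mathrm{pt}\}$. Attach a 2-handle along it. This gives an integral homology cobordism, whose other end $Y'$ is hyperbolic for all but finitely many framings by Thurston's Dehn surgery theorem. Turned upside down, the cobordism has one 2-handle and one 3-handle, so $h_3(Y)\leq h_3(Y')+1$.
\end{proof}

Since $h$ is arbitrary, it suffices to prove both theorems without requiring $Y$ to be hyperbolic.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
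Put $e=2h+5$ and $n=21e$. Apply Proposition~\ref{prop:force} to $M=P(\eta;J)\#-P$, with $\gamma_i^+=\delta_i$ and all $\gamma_i^-$ empty. The resulting manifold is $Y=P'\#-P$, which bounds a $\Z[\frac12]$-homology ball by Proposition~\ref{prop:ball2}.

Suppose that $Y$ bounds a rational homology ball $X$ with at most $h$ handles of index three. Let $\psi\colon\pi_1(X)\to F$ be given by Proposition~\ref{prop:cover}, and let $k=|F|$. Let $\wt X$ be the associated cover, with boundary $\wt Y$ and fundamental group $G=\ker\psi$. Set $V=H_1(\wt X;\Z_2)$.

\smallskip\noindent\emph{Step 1: The homology of $\wt Y$.}
The $n$ copies of $E(J)$ have $nk/3$ preimage components in total, and each is a 3-fold cyclic cover $E_3$ of $E(J)$. The knot $J$ is fibered of genus one, with homological monodromy
$B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
We have $\det(B^3-I)\neq0$, while $B^2+B+I\equiv0\pmod2$. It follows that $H_1(E_3;\Q)\cong\Q$ and
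\[
H_1(E_3;\Z_2)=\Z_2\oplus U.
\]
Here the first summand is generated by the preimage of the meridian, and $U\cong(\Z_2)^2$ is the mod $2$ homology of a fiber. The deck group of $E_3$ permutes the three non-zero elements of $U$ cyclically. (One can also see $U$ by exchanging the order of two branched covers, as in \cite[Proposition 2.1]{AMMMPS}: this identifies $\Sigma_3(K_2)$ with the double branched cover of the Borromean rings $K_3$.)

Call the copies $U_1,\dots,U_{nk/3}$ of $U$ the \emph{blocks}. The restriction of $\psi$ to $Y$ factors through the collapse $Y\to P\#-P$. The corresponding $k$-fold cover of $P\#-P$, which may be disconnected, is obtained from $\wt Y$ by replacing each $E_3$ and each lift of an $E(A_i)$ with a solid torus. Since $\pi_1(P\#-P)$ has four generators, this cover has $b_1\leq4k$ over every field. Comparing Mayer--Vietoris sequences, we find that $b_1(\wt Y;\Q)\leq4k$ and that $\bigoplus_jU_j$ embeds in $H_1(\wt Y;\Z_2)$ with codimension at most $4k$.

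Let $d$ be the rank of the $F$-equivariant map $\bigoplus_jU_j\to V$. Its kernel has dimension at most $\dim H_2(\wt X,\wt Y;\Z_2)=b_2(\wt X;\Z_2)$. Parts (b) and (c) of Lemma~\ref{lem:count} now give
\[
\frac{2nk}3-d\leq k+(d+4k+hk)+hk=d+ek,
\]
that is,
\begin{equation}\label{eq:lower}
d\geq\frac{nk}3-\frac{ek}2.
\end{equation}

\smallskip\noindent\emph{Step 2: The commutator relations.}
Let $\phi$ be any homomorphism from $\pi_1(X)/G_3$ to a finite group. Each $\pi_1(E(A_i))$ maps into $G$, so its image under $\phi$ is nilpotent and hence cyclic. Because every $\gamma_i^-$ is empty, Proposition~\ref{prop:force} shows that $\phi(\delta_i)=1$ for all $i$. The group $\pi_1(X)/G_3$ is finitely generated and virtually nilpotent, so it is residually finite. We conclude that the longitude of each copy of $J$ lies in $G_3$, as do all of its conjugates in $\pi_1(X)$.

The longitude of $J$ is the commutator of two generators of the fundamental group of the fiber. Let $\omega_j\in\Lambda^2V$ be the image of the non-zero element of $\Lambda^2U_j$. By Lemma~\ref{lem:stallings}, every $\omega_j$ comes from $H_2(\wt X)\otimes\Z_2$. If $s$ denotes the dimension of the span of the $\omega_j$, then parts (b) and (d) of Lemma~\ref{lem:count} give
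\begin{equation}\label{eq:s}
s\leq k+(4k+hk)+hk=ek.
\end{equation}

\smallskip\noindent\emph{Step 3: Averaging over the deck group.}
Choose $s$ blocks whose elements $\omega_j$ form a basis of this span, and let $V_0\leq V$ be the sum of their images. Then $\dim V_0\leq2s$, and every $\omega_j$ vanishes in $\Lambda^2(V/V_0)$. So each block $U_j$ contains a non-zero vector $x_j$ whose image lies in $V_0$. Let $\Omega=\{x_1,\dots,x_{nk/3}\}\subset\bigoplus_jU_j$.

The blocks lying over one copy of $E(J)$ contain $k$ non-zero vectors in total. The group $F$ acts simply transitively on these vectors, and one third of them belong to $\Omega$. Hence the average of $|\Omega\cap f\Omega|$ over $f\in F$ is $|\Omega|/3=nk/9$. Fix an $f$ with $|\Omega\cap f\Omega|\leq nk/9$.

Both $\Omega$ and $f\Omega$ contain exactly one non-zero vector from each block, and two distinct such vectors span the block. Thus $\Omega\cup f\Omega$ spans a subspace of codimension at most $nk/9$ in $\bigoplus_jU_j$. Its image lies in $V_0+fV_0$, and so
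\begin{equation}\label{eq:upper}
d\leq4s+\frac{nk}9.
\end{equation}
Combining \eqref{eq:lower}, \eqref{eq:s} and \eqref{eq:upper} gives $2n/9\leq9e/2$. Therefore $n\leq81e/4<21e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Choose finitely many loops on $\Sigma$, of two kinds. The loops of the first kind represent all the elements of $H_1(\Sigma;\Z_3)$. Those of the second kind are
\[
g_j=\beta\,[\alpha,\alpha']^j,\qquad j=0,1,2.
\]
Homotope these loops to a framed link in the interior of $H$. Each loop $g$ then has a copy $g^+$ in the first half of $Y(H)$ and a copy $g^-$ in the second half. If we identify $\Sigma$ with the boundary of the first half, then $g^+$ is freely homotopic to $g$ and $g^-$ is freely homotopic to $\tau^{-1}g$.

Let $n=2h+1$, and let $M$ be the connected sum of $n$ copies of $Y(H)$. List the pairs $(g^+,g^-)$ from all the summands so that the $3n$ pairs of the second kind come last. Let $Y$ be the manifold given by Proposition~\ref{prop:force}. The two halves of each summand are infected by mirror images of each other, so
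\[
Y=Y(N_1)\#\cdots\#Y(N_n),
\]
where each $N_i$ is obtained from $H$ by infections. By Proposition~\ref{prop:ball3}, $H_1(Y)\cong(\Z_3)^{4n}$ and $Y$ bounds a $\Z[\frac13]$-homology ball.

Suppose that $Y$ bounds a rational homology ball $X$ with at most $h$ handles of index three. Proposition~\ref{prop:force} applies to every finite nilpotent quotient of $G=\pi_1(X)$.

\smallskip\noindent\emph{Step 1: The image of $H_1(Y)$.}
Let $\chi\colon H_1(X)\to\Q/\Z$ be a character. Its values on $H_1(Y)$ have order one or three, so if two of them have different orders then one of them is trivial. By Proposition~\ref{prop:force}, $\chi(g^+)$ and $\chi(g^-)$ therefore have the same order for every pair.

On any one summand of $Y$, the character induces a linear functional $\lambda$ on $H_1(\Sigma;\Z_3)$. The pairs of the first kind show that $\lambda$ and $\lambda\tau^{-1}$ have the same kernel. Hence $\lambda\tau^{-1}=\pm\lambda$, and since $\tau^3=1$ we have $\lambda\tau^{-1}=\lambda$. As $\chi$ was arbitrary, the map $H_1(Y)\to H_1(X)$ factors through $Q^n$, where by~\eqref{eq:lag}
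\[
Q=H_1(\Sigma)/\big(L+(\tau-1)H_1(\Sigma)\big)=\langle a_0,b_0\rangle\cong(\Z_3)^2
\]
and $u=v=0$ in $Q$. The image of $H_1(Y)$ in the first homology of a rational homology ball has order $|H_1(Y)|^{1/2}$ \cite[Lemma 3]{CG}. Here this order is $9^n$, so $Q^n$ injects into $H_1(X)$.

Let $x_i,y_i\in V=H_1(X;\Z_3)$ be the images of $a_0,b_0$ from the $i$th summand. By Lemma~\ref{lem:count}(a), the finite group $H_1(X)/Q^n$ is generated by $h$ elements. The exact sequence
\[
\operatorname{Tor}\big(H_1(X)/Q^n,\Z_3\big)\longrightarrow Q^n\longrightarrow V
\]
shows that the $2n$ vectors $x_i,y_i$ span a subspace of dimension at least $2n-h$. We can thus discard at most $h$ of them to obtain a linearly independent set, and at least $n-h$ of the pairs $x_i,y_i$ remain intact. Consequently
\begin{equation}\label{eq:wedge}
\dim\operatorname{span}\{x_i\wedge y_i\mid 1\leq i\leq n\}\geq n-h.
\end{equation}

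\smallskip\noindent\emph{Step 2: The commutator relations.}
We claim that each $x_i\wedge y_i$ comes from $H_2(X)\otimes\Z_3$. Suppose that one does not. By Lemma~\ref{lem:stallings}, there is a quotient $\phi\colon G/G_3\to\Gamma$ whose commutator subgroup has order three and is generated by $\omega=\phi([\alpha,\alpha'])$, where $\alpha,\alpha'$ are taken in the $i$th summand. The group $\Gamma$ is finite because $H_1(X)$ is finite, and $\omega$ is central.

Since $v=0$ in $Q$, the curves of the second kind in all the summands are null-homologous in $X$. So $\phi$ sends them into $\langle\omega\rangle$. Commutators in $\Gamma$ depend only on homology classes in $X$, so Step 1 gives $\phi([\tau^{-1}\alpha,\tau^{-1}\alpha'])=\omega$. Together with~\eqref{eq:pair}, this shows that in the $i$th summand
\[
\phi(g_j^-)=\phi(g_0^-)\,\omega^j\qquad\text{and}\qquad\phi(g_j^+)=\phi(g_j^-)\,\omega^{\pm1}.
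\]
For one value of $j$ we therefore have $\phi(g_j^-)=1$ and $\phi(g_j^+)\neq1$. It follows that the last pair in our list whose two orders differ is of the second kind. Its orders must be one and three, contrary to Proposition~\ref{prop:force}. This proves the claim.

By Lemma~\ref{lem:count}(d) with $k=1$, we have $\dim(H_2(X)\otimes\Z_3)\leq h$. The claim and~\eqref{eq:wedge} now give $n-h\leq h$, which contradicts $n=2h+1$.
\end{proof}

\appendix
\section{Computation of homology and signatures}\label{app}

\begin{lem}\label{lem:homology}
For $L$ as in~\eqref{eq:lag}, we have $H_1(\Sigma)/(L+\tau^{-1}L)\cong(\Z_3)^4$.
\end{lem}

\begin{proof}
The group $H_1(\Sigma)/L$ is free on $a_0,a_1,b_0,b_2$, and in it $a_2=2a_0+2a_1$ and $b_1=2b_0+2b_2$. In this group the remaining relators are
\begin{align*}
c_1-\tau^{-1}c_1&=3a_1-3a_2=-6a_0-3a_1,\\
c_3-\tau^{-1}c_3&=a_0+a_1-2a_2=-3a_0-3a_1,\\
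c_2-\tau^{-1}c_2&=3b_0-3b_1=-3b_0-6b_2,\\
c_4-\tau^{-1}c_4&=-2b_0+b_1+b_2=3b_2.
\end{align*}
They generate the same subgroup as $3a_0,3a_1,3b_0,3b_2$.
\end{proof}

\begin{lem}\label{lem:signature}
For $N\geq1$, let $-s(k)$ be the average of the Levine--Tristram signature of $T_{2,2N+1}$ over the $k$th roots of unity. Then $s(1)=0$, and $N/5\leq s(k)\leq2N$ for all $k\geq2$.
\end{lem}

\begin{proof}
The function $-\sigma(e^{i\vartheta})$ is even in $\vartheta$. On $[0,\pi]$ it increases from $0$ to $2N$, with a jump of two at each of the points $(2j-1)\pi/(2N+1)$ for $1\leq j\leq N$. The jumps with $j\leq\lceil N/2\rceil$ occur before $2\pi/3$. Hence $-\sigma(e^{i\vartheta})\geq N$ for $\vartheta\in[2\pi/3,4\pi/3]$. This arc contains one $k$th root of unity when $k=2$, and at least $\lfloor k/3\rfloor\geq k/5$ of them when $k\geq3$.
\end{proof}

\end{document}
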